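\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Expl}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}

\title{$K$-equivalence and the finiteness of Fourier-Mukai partners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a smooth complex projective variety such that $K_X$ or $-K_X$ is
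big. Kawamata proved that every Fourier-Mukai partner of $X$ is
$K$-equivalent to $X$. We prove that there are only finitely many partners,
without assuming that $X$ is minimal or of Fano type. In particular,
Kawamata's finiteness conjecture holds for all varieties of general type.
The hypothesis is optimal: in each dimension at least $3$, finiteness fails
for every other value of the Iitaka dimension of $K_X$ or of $-K_X$.
\end{abstract}

\section{Introduction}

We work over $\mathbb{C}$. For a smooth projective variety $X$, we write
$D(X)$ for the bounded derived category of coherent sheaves.

\begin{Defn}
Let $X$ and $Y$ be smooth and projective. We call $Y$ a
{\it Fourier-Mukai partner} of $X$ if there is a $\mathbb{C}$-linear exact
equivalence $D(X) \cong D(Y)$. We write $Y \le_K X$ if there are birational
morphisms $f: Z \to X$ and $g: Z \to Y$ from a smooth projective variety and
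an effective divisor $E$ such that $f^*K_X \sim g^*K_Y + E$. When $E = 0$,
the two varieties are {\it $K$-equivalent}.
\end{Defn}

Our starting point is Kawamata's extension of the reconstruction theorem of
Bondal and Orlov \cite{BO}:

\begin{Thm}[{\cite[Theorem 1.4 (2)]{K02}}]\label{DK}
If $K_X$ or $-K_X$ is big, then every Fourier-Mukai partner of $X$ is
$K$-equivalent to $X$.
\end{Thm}

This theorem does not say how many partners there are. The same paper
proposes the following answer:

\begin{Conj}[{\cite[Conjecture 1.5]{K02}}]\label{FM}
The Fourier-Mukai partners of a smooth projective variety fall into finitely
many isomorphism classes.
\end{Conj}

The conjecture holds for surfaces (\cite{BM}, \cite{K02}), abelian varieties
(\cite{O}) and toric varieties (\cite{K13}). The set of partners is always
countable (\cite{AT}), but Lesieutre \cite{Le} found a rational $3$-fold for
which it is infinite. Theorem~\ref{DK} and the finiteness theorems of
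\cite{BCHM} give the conjecture when $K_X$ is nef and big, and when $X$ is of
Fano type. This argument does not cover the whole range of
Theorem~\ref{DK}. The varieties which are $K$-equivalent to a non-minimal
variety of general type are not minimal models, and a variety with big
anticanonical divisor need not be of Fano type.

We prove finiteness under the hypothesis of Theorem~\ref{DK} alone. To our
knowledge this is new already for $3$-folds of general type.

\begin{Thm}\label{main}($=$ Theorem~\ref{main'})
Let $X$ be a smooth projective variety such that $K_X$ or $-K_X$ is big.
Then the following hold:

(1) Up to isomorphism, there are only finitely many smooth projective
varieties $Y$ such that $Y \le_K X$.

(2) Up to isomorphism, $X$ has only finitely many Fourier-Mukai partners.
\end{Thm}

We also prove (1) for klt pairs (Theorem~\ref{pairs}) and (2) for orbifolds
(Corollary~\ref{orbifold}). No other value of the Iitaka dimension gives the
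same conclusion:

\begin{Thm}\label{sharp}($=$ Theorem~\ref{sharp'})
Let $n \ge 3$ and $k \in \{-\infty, 0, 1, \dots, n-1\}$, and choose a sign.
Then there is a smooth projective $n$-fold $X$ with $\kappa(X, \pm K_X) = k$
which has infinitely many pairwise non-isomorphic Fourier-Mukai partners.
\end{Thm}

Thus Conjecture~\ref{FM} holds for all $n$-folds with a given value $k$ of
$\kappa(X,K_X)$, or of $\kappa(X,-K_X)$, if and only if $n \le 2$ or $k = n$.

We do not decompose $K$-equivalences into flops. Theorem~\ref{main} is
deduced from the following statement, in which nothing is assumed about the
positivity of the canonical divisor:

\begin{Thm}\label{models}($=$ Theorem~\ref{models'})
Let $V$ be a normal $\Q$-factorial projective variety and $A$ an ample
$\Q$-divisor on $V$. Then there are only finitely many birational
contractions $\phi: V \dashrightarrow W$ to $\Q$-factorial projective
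varieties such that $(W, \phi_*G)$ is klt for every effective $\Q$-divisor
$G \sim_{\Q} A$.
\end{Thm}

After recalling the minimal model theory in \S 2, we bound the Cartier
indices on all these $W$ in \S 3. The method is that of Han, Qi and Zhuang
\cite{HQZ}, who used local volumes to bound the indices along a minimal model
program of general type. We combine it with the bound for the length of
extremal rays, in the manner of Shokurov \cite{Sh}, and find that the
negative extremal rays of all the $W$ lie in one finite set. It follows that
each $W$ reaches a minimal model or a Mori fiber space in a bounded number of
steps, and that each step can be undone in only finitely many ways. In \S 4
we show by induction on the dimension that there are finitely many end
results. Theorem~\ref{main} is proved in \S 5. In \S 6 we prove
Theorem~\ref{sharp} by adapting the idea of \cite{Le} to elliptic $3$-folds.


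\section{Models and extremal rays}

We use the terminology of \cite{KM}. A divisor has rational coefficients
unless it is called Weil or Cartier. In a pair $(X,\Delta)$, the variety $X$
is normal and projective and $\Delta$ is effective. We denote by $|A|_{\Q}$
the set of effective divisors which are $\Q$-linearly equivalent to $A$, and
by $N^1(X)$ the $\Q$-vector space of numerical classes of $\Q$-Cartier
divisors. The canonical divisors of birationally identified varieties are
defined by the same rational form.

\begin{Defn}
A {\it model} of a normal projective variety $V$ is a normal projective
variety $W$ with a birational map $\phi: V \dashrightarrow W$. Two models are
regarded as equal if the induced birational map between them is an
isomorphism. A model is a {\it birational contraction} if $\phi^{-1}$
contracts no divisor. In this case $\Ex(W)$ denotes the finite set of prime
divisors on $V$ contracted by $\phi$, and we put $G_W = \phi_*G$ for a
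divisor $G$ on $V$.
\end{Defn}

A dominant rational map $\psi$ from $V$ to a $\Q$-factorial projective
variety is a morphism outside a subset of codimension at least $2$. So it
defines a pull-back $\psi^*$ of divisors, which preserves effectivity and
$\Q$-linear equivalence.

Assume that $V$ and a birational contraction $W$ are both $\Q$-factorial, and
let $p: Z \to V$ and $q: Z \to W$ be a common resolution. If $G \equiv 0$,
then $p^*G - q^*G_W$ is $q$-exceptional and numerically $q$-trivial, so it is
zero by the negativity lemma. Hence $G \mapsto G_W$ induces a surjection
$N^1(V) \to N^1(W)$. A curve $C \subset W$ therefore defines a non-zero linear
form
\[
\ell_C: N^1(V) \to \Q, \qquad \ell_C(G) = (G_W \cdot C),
\]
which determines the numerical class of $C$. These forms allow us to compare
curves on different models.

We need the following results of the minimal model theory.

\begin{Thm}\label{MMP}
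Let $(W,\Theta)$ be a klt pair of dimension $n$.

(1) {\rm (\cite{K91}, \cite[Theorems 3.7 and 3.25]{KM})}
The cone and contraction theorems hold over any projective base $T$. Each
$(K_W+\Theta)$-negative extremal ray of $\overline{NE}(W/T)$ contains a curve
$C$ with $((K_W+\Theta) \cdot C) \ge -2n$. A $\Q$-Cartier divisor of degree
$0$ on the ray is $\Q$-linearly equivalent to a pull-back by its contraction.
If $H$ is ample, then only finitely many extremal rays are
$(K_W+\Theta+H)$-negative.

(2) {\rm (\cite[Corollary 1.4.1]{BCHM}, \cite[Chapter 3]{KM})}
Flips exist. Flips and divisorial contractions take $\Q$-factorial klt pairs
to $\Q$-factorial klt pairs, and the base of a $\Q$-factorial Mori fiber
space is $\Q$-factorial.

(3) {\rm (\cite[Proposition 2.36]{KM}, \cite[Corollary 1.4.3]{BCHM})}
Only finitely many exceptional divisors over $W$ have discrepancy $\le 0$.
Any set of such divisors, possibly empty, is the set of exceptional divisors
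of a projective birational morphism $W' \to W$ with $W'$ $\Q$-factorial.

(4) {\rm (\cite[Corollary 3.9.2 and Theorem E]{BCHM})}
Assume that $W$ is $\Q$-factorial, $\Theta$ is big and $K_W+\Theta$ is nef.
Then $K_W+\Theta$ is semiample. Moreover there are only finitely many
$\Q$-factorial models which are isomorphic to $W$ in codimension $1$ and on
which the transform of $K_W+\Theta$ is nef.
\end{Thm}

In (4) we note that the models in question are weak log canonical models of
$(W,\Theta)$ by the negativity lemma.

Let $R$ be an extremal ray of $\overline{NE}(W/T)$ which contains a curve.
A curve $C$ in $R$ is called {\it minimal} if it has the smallest degree with
respect to an ample Cartier divisor. By (1), a minimal curve satisfies
\begin{equation}\label{length}
((K_W+\Theta) \cdot C) \ge -2n
\quad \text{for every $\Theta$ such that $(W,\Theta)$ is klt.}
\end{equation}
The point is that one curve serves for all $\Theta$.

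\begin{Lem}\label{forms}
Let $W$ be a $\Q$-factorial birational contraction of a $\Q$-factorial
variety $V$. Let $\pi: W \to T$ be a morphism with connected fibers onto a
normal projective variety whose contracted curves are all numerically
proportional, and let $C$ be one of them.

(1) If $\dim T < \dim W$, then $\ell_C(Q) \ge 0$ for every prime divisor $Q$
on $V$.

(2) If $\pi$ is birational and contracts a prime divisor $E_W$, then $E$ is
the only prime divisor on $V$ with $\ell_C(E) < 0$.

(3) In the cases (1) and (2), $\ell_C(B) \ge 0$ for every very ample divisor
$B$ on $V$.

(4) Assume that $\pi$ is a flipping contraction for a klt pair, with flip
$\pi^+: W^+ \to T$. Then a curve $C^+ \subset W^+$ is contracted by $\pi^+$
if and only if $\ell_{C^+}$ is proportional to $\ell_C$, and the ratio is
then negative.
\end{Lem}

\begin{proof}
The contracted curves cover $W$ in (1) and $E_W$ in (2). So a prime divisor
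on $W$, other than $E_W$ in (2), does not contain all of them and has
non-negative degree on $C$. In (2) we have $(E_W \cdot C) < 0$ by the
negativity lemma. For (3), we move $B$ so that it does not contain $E$.

(4) If $\ell_C(G) = 0$, then $G_W \sim_{\Q} \pi^*P$ for some $P$, hence
$G_{W^+} \sim_{\Q} (\pi^+)^*P$. Therefore $\ell_{C^+}$ is proportional to
$\ell_C$ when $C^+$ is contracted. The converse follows by choosing $G$ so
that $P$ is ample. The ratio is negative because the degree of the log
canonical divisor changes its sign.
\end{proof}

\begin{Lem}\label{unique}
Let $V \dashrightarrow T$ be a dominant rational map of normal projective
varieties and $N$ a divisor on $V$. Let $W$ and $W'$ be birational
contractions of $V$ such that $\Ex(W) = \Ex(W')$. Assume that the induced maps
$\pi: W \to T$ and $\pi': W' \to T$ are morphisms and that $-N_W$ and
$-N_{W'}$ are ample over $T$. Then $W = W'$.
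\end{Lem}

\begin{proof}
The two models are isomorphic in codimension $1$. Hence, for sufficiently
divisible $d$, the algebras $\bigoplus_{i \ge 0} \pi_*\mathcal{O}_W(-idN_W)$
and $\bigoplus_{i \ge 0} \pi'_*\mathcal{O}_{W'}(-idN_{W'})$ coincide. Both
models are the relative $\mathrm{Proj}$ of this algebra.
\end{proof}

We also need a standard consequence of the canonical bundle formula:

\begin{Lem}\label{descent}
Let $\pi: W \to S$ be a morphism with connected fibers onto a normal
$\Q$-factorial projective variety, and $\Gamma$ an effective divisor on $S$.
Assume that $(W,G)$ is klt, $-(K_W+G)$ is $\pi$-ample and
$G \ge \pi^*\Gamma$. Then $(S,\Gamma)$ is klt.
\end{Lem}

\begin{proof}
By adding a general ample divisor to $G$, we obtain a klt pair $(W,\Theta)$
such that $\Theta \ge G$ and $K_W+\Theta \sim_{\Q} \pi^*L$ for a divisor $L$
on $S$. For a prime divisor $P$ on a resolution $\mu: S' \to S$, let
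$t_P > 0$ be the log canonical threshold, over the generic point of $P$, of
the pull-back of $P$ with respect to the crepant pull-back of $(W,\Theta)$.
We put
\[
\Xi' = \sum_P (1-t_P)P, \qquad M' = \mu^*L - K_{S'} - \Xi'.
\]
By \cite{K98} and \cite[Theorem 0.2]{A}, the divisor $M'$ is nef on every
sufficiently high $S'$. We take such an $S'$ which is also a log resolution of
$(S,\Gamma)$, and set $\Xi = \mu_*\Xi'$ and $M = \mu_*M'$.

If $P$ is a prime divisor on $S$ and a component of $\pi^*P$ dominating $P$
has multiplicity $e \ge 1$, then $e(\mult_P\Gamma + t_P) \le 1$. Thus
$\Gamma \le \Xi$. We have $\mu^*M \ge M'$ by the negativity lemma. Therefore
\[
\mu^*(K_S+\Gamma) \le \mu^*(K_S+\Xi) = \mu^*L - \mu^*M \le K_{S'} + \Xi',
\]
and all the coefficients of $\Xi'$ are less than $1$.
\end{proof}


\section{From singularities to extremal rays}

In this section and the next, $V$ is a normal $\Q$-factorial projective
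variety of dimension $n$, and $A$ is an ample divisor on $V$.

\begin{Defn}
We denote by $\M = \M(V,A)$ the set of $\Q$-factorial birational contractions
$W$ of $V$ such that $(W,G_W)$ is klt for all $G \in |A|_{\Q}$.
\end{Defn}

We assume that $n > 0$. Since $\M$ depends only on the $\Q$-linear
equivalence class of $A$, we may assume that
\[
A = \frac 1m (B_1 + \dots + B_s),
\]
where $m$ is a positive integer and the $B_j$ are effective very ample
Cartier divisors which span $N^1(V)$. We put $N = K_V + A$.

By a {\it step} we mean a flip or a divisorial contraction of an
$N_W$-negative extremal ray of some $W \in \M$. It is a step of the minimal
model program for all the pairs $(W,G_W)$ with $G \in |A|_{\Q}$ at once. So
its result belongs to $\M$ again.

The {\it local volume} (\cite{Li}) of a closed point $w$ on a klt variety $W$
of dimension $n$ is given, according to \cite[Theorem 27]{Liu}, by
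\[
\widehat{\mathrm{vol}}(w,W) = \inf_{\mathfrak{a}} \,
\lct(\mathfrak{a})^n e(\mathfrak{a}).
\]
Here $\mathfrak{a}$ runs over the $\mathfrak{m}_w$-primary ideals, $\lct$ is
the log canonical threshold and $e$ is the Hilbert-Samuel multiplicity.

\begin{Thm}[\cite{LX}, \cite{XZ}]\label{XZ}
The Cartier index at $w$ of any $\Q$-Cartier Weil divisor on $W$ is at most
$n^n/\widehat{\mathrm{vol}}(w,W)$.
\end{Thm}

Indeed, the cyclic cover defined by the divisor multiplies the local volume
by the index (\cite[Theorem 1.3]{XZ}), and a local volume never exceeds $n^n$
(\cite[Theorem 1.6]{LX}).

The argument for the next lemma follows \cite{HQZ}.

\begin{Lem}\label{index}
There is a positive integer $r$ such that, for every $W \in \M$ and every
Weil divisor $D$ on $W$, the divisors $rD$ and $rN_W$ are Cartier.
\end{Lem}

\begin{proof}
Let $w \in W$ be a closed point and $\mathfrak{a}$ an
$\mathfrak{m}_w$-primary ideal. Let $t$ be a positive rational number such
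that $t^ne(\mathfrak{a}) < (A^n)$. For large and divisible $k$, the divisor
$kA_W$ is Cartier, $H^0(V,kA)$ is a subspace of $H^0(W,kA_W)$, and
\[
h^0(V,kA) = \frac{(A^n)}{n!}k^n + o(k^n), \qquad
\dim \mathcal{O}_{W,w}/\mathfrak{a}^{tk}
= \frac{t^ne(\mathfrak{a})}{n!}k^n + o(k^n).
\]
So there is a $G \in |A|_{\Q}$ such that a local equation of $kG_W$ lies in
$\mathfrak{a}^{tk}$. Since $(W,G_W)$ is klt, we have
$\lct(\mathfrak{a}) \ge t$. It follows that
$\widehat{\mathrm{vol}}(w,W) \ge (A^n)$. By Theorem~\ref{XZ}, we can take
$r = m \cdot \lfloor n^n/(A^n) \rfloor!$.
\end{proof}

Let $\Lambda$ be the set of linear forms $\ell$ on $N^1(V)$ such that
\[
r\ell(B_j) \in \mathbb{Z} \quad \text{and} \quad
|\ell(B_j)| \le m(2n+4n^2r) \qquad (j = 1,\dots,s).
\]
It is a finite set because the $B_j$ span $N^1(V)$.

\begin{Prop}\label{rays}
Let $W \in \M$, and let $C$ be a minimal curve of an $N_W$-negative extremal
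ray of $\overline{NE}(W)$. Then $\ell_C \in \Lambda$.
\end{Prop}

\begin{proof}
We write $\ell = \ell_C$. The integrality follows from Lemma~\ref{index}.
We apply (\ref{length}) to the transforms of $A$, $A - \frac 1m B_j$ and
$\frac 1m B_j$. Since $\ell(N) < 0$, we obtain
\begin{equation}\label{three}
\ell(N) \ge -2n, \qquad
\ell(B_j) < 2nm, \qquad
\ell(B_j) \ge -m(2n + \ell(K_V)).
\end{equation}
If the contraction $W \to T$ of the ray is not small, then $\ell(B_j) \ge 0$
by Lemma~\ref{forms}~(3), and we are done. If it is small, then it is enough
to prove that $\ell(K_V) \le 4n^2r$.

We may assume that $\ell(K_V) > 0$. Let $W^+ \to T$ be the flip. By
Lemma~\ref{forms}~(4), the divisor $K_{W^+}$ is negative on the curves
contracted to $T$. Since $W^+$ is klt, one of these curves $C^+$ satisfies
$(K_{W^+} \cdot C^+) \ge -2n$. If we write $\ell_{C^+} = -c\,\ell$ with
$c > 0$, this means that $c\,\ell(K_V) \le 2n$. On the other hand $W^+$
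belongs to $\M$, so Lemma~\ref{index} and (\ref{three}) give
\[
\frac 1r \le (N_{W^+} \cdot C^+) = -c\,\ell(N) \le 2nc.
\]
Therefore $\ell(K_V) \le 2n/c \le 4n^2r$.
\end{proof}

We say that $W \in \M$ is {\it final} if either $N_W$ is nef, or some
$N_W$-negative extremal ray defines a Mori fiber space.

\begin{Cor}\label{steps}
(1) Every $W \in \M$ can be transformed into a final model by at most
$\#\Lambda$ steps.

(2) For a given $W' \in \M$, there are only finitely many $W \in \M$ from
which $W'$ is obtained by one step.
\end{Cor}

\begin{proof}
(1) We use the minimal model program with scaling of a general divisor. Let
$\Lambda^- = \{\ell \in \Lambda \mid \ell(N) < 0\}$. We choose a divisor $H$ on
$V$ such that $H_W$ is ample and such that the numbers
\[
t(\ell) = -\ell(H)/\ell(N) \qquad (\ell \in \Lambda^-)
\]
are different for non-proportional forms. This is possible because the first
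condition defines a non-empty open subset of $N^1(V)$, while the second
removes finitely many hyperplanes.

We put $W_0 = W$ and $t_{-1} = 0$. Suppose that $W_i \in \M$ is not final and
that $(H + t_{i-1}N)_{W_i}$ is nef. Among the forms of the minimal curves of
the $N_{W_i}$-negative extremal rays, we choose $\ell_i \in \Lambda^-$ for
which $t_i = t(\ell_i)$ is smallest. Then $t_i \ge t_{i-1}$, and
$(H+t_iN)_{W_i}$ is nef by the cone theorem. Let $W_{i+1}$ be the result of
the step for the chosen ray. Since $(H+t_iN)_{W_i}$ has degree $0$ on the ray,
it comes from the base of the contraction. So $(H+t_iN)_{W_{i+1}}$ is nef,
and we can continue.

The forms $\ell_i$ and $\ell_{i+1}$ are not proportional. Indeed, if the step
contracts a divisor $E$, then $\ell_i(E) < 0 = \ell_{i+1}(E)$. If it is a
flip, then the ratio would be negative by Lemma~\ref{forms}~(4), although both
forms are negative on $N$. Hence the sequence $t_0, t_1, \dots$ is strictly
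increasing, and the $\ell_i$ are distinct elements of $\Lambda$.

(2) We fix the type of the step and the form $\ell \in \Lambda$ of a minimal
curve of its ray. Let $W \to T$ be the contraction. In the divisorial case,
$T = W'$ and $\Ex(W) = \Ex(W') \setminus \{E\}$, where $E$ is determined by
$\ell$ by Lemma~\ref{forms}~(2). In the flipping case, $\Ex(W) = \Ex(W')$, and
$\ell$ determines the curves contracted by $W' \to T$ by
Lemma~\ref{forms}~(4), hence $T$ itself. In both cases $W$ is determined by
Lemma~\ref{unique}.
\end{proof}


\section{Finiteness of models}

It remains to count the final models. We begin with the divisors which they
contract. For a model $\phi: V \dashrightarrow W$ in $\M$, we define numbers
$a_W(E)$ by
\[
N = \phi^*N_W + \sum_{E \in \Ex(W)} a_W(E)E.
\]
They do not change when $A$ is replaced by $G \in |A|_{\Q}$. So the
discrepancy of $E$ with respect to $(W,G_W)$ is $a_W(E) - \mult_E G$. In
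particular $a_W(E) > -1$.

\begin{Lem}\label{low}
Let $\mathcal{E}$ be the set of prime divisors $E$ on $V$ such that
$E \in \Ex(W)$ and $a_W(E) \le 0$ for some $W \in \M$. Then $\mathcal{E}$ is
finite.
\end{Lem}

\begin{proof}
By Theorem~\ref{MMP}~(3), there is a birational morphism $\pi: W' \to W$ from
a $\Q$-factorial projective variety whose only exceptional divisor is
$E_{W'}$. For every $G \in |A|_{\Q}$ we have
\[
K_{W'} + G_{W'} - a_W(E)E_{W'} = \pi^*(K_W+G_W).
\]
Hence $W' \in \M$. Every divisor on $W'$ is the sum of a pull-back from $W$
and a multiple of $E_{W'}$, so $\overline{NE}(W'/W)$ is a ray. Let $C$ be a
minimal curve in it. We have $\ell_C(B_j) \ge 0$ by Lemma~\ref{forms}~(3). By
applying (\ref{length}) to the transform of $A - \frac 1m B_j - a_W(E)E$, we
obtain $\ell_C(B_j) \le 2nm$. Therefore $\ell_C \in \Lambda$. Since $\ell_C$
determines $E$ by Lemma~\ref{forms}~(2), the set $\mathcal{E}$ is finite.
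\end{proof}

\begin{Lem}\label{nef}
There are only finitely many $W \in \M$ such that $N_W$ is nef.
\end{Lem}

\begin{proof}
By Lemma~\ref{low}, we may fix the set
$I = \{E \in \Ex(W) \mid a_W(E) \le 0\}$. We have
\[
N_I := N + \sum_{E \in I} E = \phi^*N_W + F,
\]
where $F$ is an effective divisor whose set of components is $\Ex(W)$. Since
$A_W$ is big, $N_W$ is semiample by Theorem~\ref{MMP}~(4). So $|N_I|_{\Q}$ is
not empty. We fix a member $D$, independently of $W$. As $D - N_I$ is a
rational multiple of a principal divisor, we have $D = \phi^*D_W + F \ge F$.
Hence $\Ex(W)$ consists of components of $D$, and there are finitely many
possibilities for it.

Models with the same set $\Ex(W)$ are isomorphic in codimension $1$. So the
assertion follows from Theorem~\ref{MMP}~(4).
\end{proof}

\begin{Lem}\label{Mori}
Assume that $\M(S_0,A_0)$ is finite for every smooth projective variety $S_0$
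of dimension less than $n$ and every ample divisor $A_0$ on it. Then there
are only finitely many $W \in \M$ on which an $N_W$-negative extremal ray
defines a Mori fiber space $\pi: W \to S$.
\end{Lem}

\begin{proof}
By Proposition~\ref{rays}, we may fix the form $\ell \in \Lambda$ of a minimal
curve of the ray.

{\it Step 1. The function field of $S$ is determined by $\ell$.}
Let $Q$ be a prime divisor on $V$. We have $\ell(Q) = 0$ if and only if either
$Q \in \Ex(W)$ or $Q_W$ does not dominate $S$. A non-zero rational function on
$W$ comes from $S$ if and only if no component of its divisor dominates $S$,
that is, if and only if $\ell$ vanishes on all the components of its divisor
on $V$. So the subfield $\mathbb{C}(S) \subset \mathbb{C}(V)$ depends only on
$\ell$.

If a prime divisor $Q_W$ does not dominate $S$, then it is the pull-back of an
effective divisor on $S$ by Theorem~\ref{MMP}~(1), hence a positive multiple of
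$\pi^*P$ for a prime divisor $P$ on $S$. Thus exactly one prime divisor $Q_W$
lies over each prime divisor $P$ on $S$. The restriction of $\ord_Q$ to
$\mathbb{C}(S)$ is $e \cdot \ord_P$, where $e$ is the multiplicity of $Q_W$ in
$\pi^*P$.

{\it Step 2. The bases $S$ are birational contractions of one variety.}
Let $S_1$ be a smooth projective model of the field $\mathbb{C}(S)$. The
rational map $V \dashrightarrow S_1$ is a smooth morphism on a dense open
subset $U$. Let $P$ and $Q$ be as above. If $Q$ meets $U$, then its image in
$S_1$ has codimension at most $1$, so $P$ appears as a divisor on $S_1$. Only
finitely many $Q$ are disjoint from $U$, and $Q$ determines the valuation
$\ord_P$. Hence there is a smooth projective model $S_0$ of $S_1$ of which all
the $S$ are birational contractions.

{\it Step 3. There are finitely many $S$.}
Let $\psi: V \dashrightarrow S_0$ be the induced map. We choose an ample
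divisor $A_0$ on $S_0$ so small that $A - \psi^*A_0$ is ample, and take
$F \in |A - \psi^*A_0|_{\Q}$. For $\Gamma \in |A_0|_{\Q}$, we put
$G = \psi^*\Gamma + F \in |A|_{\Q}$. With $P$, $Q$ and $e$ as in Step~1, the
coefficient of $Q$ in $\psi^*\Gamma$ and that of $Q_W$ in $\pi^*\Gamma_S$ are
both equal to $e \cdot \mult_P\Gamma$. Hence $G_W \ge \pi^*\Gamma_S$. The
variety $S$ is $\Q$-factorial, so $(S,\Gamma_S)$ is klt by
Lemma~\ref{descent}. Therefore $S$ belongs to the finite set $\M(S_0,A_0)$.

{\it Step 4. There are finitely many $W$ over a fixed $S$.}
We fix one of them, say $W^0$. Let $Q \in \Ex(W) \setminus \Ex(W^0)$. Then
$\ell(Q) = 0$, so $Q_{W^0}$ is the prime divisor of $W^0$ over some prime
divisor $P$ on $S$. Let $Q'_W$ be the prime divisor of $W$ over $P$. Since
$Q' \ne Q$, we have $Q' \in \Ex(W^0)$. Now $Q'$ determines $P$, and $P$
determines $Q$. Hence $Q$ lies in a finite set which is independent of $W$.
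So there are finitely many possibilities for $\Ex(W)$, and we conclude by
Lemma~\ref{unique}.
\end{proof}

\begin{Thm}\label{models'}
The set $\M(V,A)$ is finite for every normal $\Q$-factorial projective variety
$V$ and every ample divisor $A$ on it.
\end{Thm}

\begin{proof}
We use induction on $n = \dim V$, the case $n = 0$ being trivial. There are
finitely many final models by Lemmas~\ref{nef} and \ref{Mori}. By
Corollary~\ref{steps}~(2), only finitely many members of $\M$ can be
transformed into a final model by at most $\#\Lambda$ steps. By
Corollary~\ref{steps}~(1), these are all the members.
\end{proof}


\section{From $K$-equivalence to finiteness}

\begin{Defn}
Let $(X,\Delta)$ and $(Y,\Delta')$ be klt pairs such that $Y$ is a model of
$X$, and let $f: Z \to X$ and $g: Z \to Y$ be a common resolution. We write
$(Y,\Delta') \preceq (X,\Delta)$ if the divisor
\[
f^*(K_X+\Delta) - g^*(K_Y+\Delta')
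\]
is effective and $g$-exceptional. In this case $\Delta'$ is determined by the
model $Y$. The pairs are {\it $K$-equivalent} if this divisor is zero.
\end{Defn}

We recall a well-known fact:

\begin{Lem}\label{alpha}
Let $(X,\Delta)$ be a klt pair and $L$ a big $\Q$-Cartier divisor. Then, for a
sufficiently small rational number $\epsilon > 0$, the pair $(X,\Delta+D)$ is
klt for all $D \in |\epsilon L|_{\Q}$.
\end{Lem}

\begin{proof}
On a log resolution $\m: Z \to X$, we have
$\mu^*(K_X+\Delta) \le K_Z + (1-\delta)E$ for a reduced simple normal crossing
divisor $E$ and a rational number $0 < \delta < 1$. Let $H$ be very ample on
$Z$ and $d = (\mu^*L \cdot H^{\dim Z-1})$. If $D \in |L|_{\Q}$, then $\mu^*D$
has multiplicity at most $d$ at every point, so $(Z,\frac 1{2d}\mu^*D)$ is
klt. Since $(Z,E)$ is log canonical, the pair
$(Z,(1-\delta)E + \frac{\delta}{2d}\mu^*D)$ is klt. Thus any
$\epsilon \le \delta/(2d)$ will do.
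\end{proof}

\begin{Thm}\label{pairs}
Let $(X,\Delta)$ be a klt pair such that $K_X+\Delta$ or $-(K_X+\Delta)$ is
big. Then there are only finitely many models $(Y,\Delta')$ such that
$(Y,\Delta') \preceq (X,\Delta)$. In particular, there are only finitely many
$K$-equivalent models.
\end{Thm}

\begin{proof}
We extract all the exceptional divisors of discrepancy $\le 0$ by
Theorem~\ref{MMP}~(3), and replace $(X,\Delta)$ by its crepant pull-back. So
we may assume that $X$ is $\Q$-factorial and that all the exceptional divisors
over $X$ have positive discrepancy.

Let $(Y,\Delta') \preceq (X,\Delta)$. A prime divisor $P$ on $Y$ has
discrepancy $-\mult_P\Delta' \le 0$ with respect to $(X,\Delta)$. Hence $Y$ is
a birational contraction of $X$ and $\Delta' = \Delta_Y$. Let $W \to Y$ be a
small projective birational morphism with $W$ $\Q$-factorial. On a common
resolution $f: Z \to X$ and $g: Z \to W$, we have
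\[
E := f^*(K_X+\Delta) - g^*(K_W+\Delta_W) \ge 0.
\]

Let $L = \pm(K_X+\Delta)$ be the big divisor, and take $\epsilon < 1$ as in
Lemma~\ref{alpha}. We write $\epsilon L \sim_{\Q} A + F$ with $A$ ample and $F$
effective. These choices are independent of $Y$. For $G \in |A|_{\Q}$, the
divisor $D = G + F$ differs from $\pm\epsilon(K_X+\Delta)$ by a rational
multiple of a principal divisor. Therefore
\[
f^*(K_X+\Delta+D) - g^*(K_W+\Delta_W+D_W) = (1 \pm \epsilon)E \ge 0.
\]
Since $(X,\Delta+D)$ is klt, so are $(W,\Delta_W+D_W)$ and $(W,G_W)$. Thus $W$
belongs to $\M(X,A)$, which is finite by Theorem~\ref{models'}.

We finally show that each $W$ gives rise to finitely many $Y$. The morphism
$W \to Y$ is determined by a face of $\overline{NE}(W)$ on which
$K_W+\Delta_W$ vanishes. We write $L_W \sim_{\Q} A' + F'$ with $A'$ ample and
$F'$ effective, and take $\delta > 0$ such that $(W,\Delta_W+\delta F')$ is
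klt. On such a face, the divisor
$K_W + \Delta_W + \delta F' + \frac{\delta}2 A'$ agrees with
$-\frac{\delta}2 A'$. By Theorem~\ref{MMP}~(1), all these faces are spanned by
subsets of one finite set of extremal rays.
\end{proof}

\begin{Thm}\label{main'}
Let $X$ be a smooth projective variety such that $K_X$ or $-K_X$ is big.
Then the following hold:

(1) Up to isomorphism, there are only finitely many smooth projective
varieties $Y$ such that $Y \le_K X$.

(2) Up to isomorphism, $X$ has only finitely many Fourier-Mukai partners.
\end{Thm}

\begin{proof}
(1) If $f^*K_X \sim g^*K_Y + E$ with $E \ge 0$, then
$K_{Z/Y} \sim K_{Z/X} + E$. The divisor $K_{Z/Y}$ is effective and
$g$-exceptional, so it is the only member of its linear system. Hence
$K_{Z/Y} = K_{Z/X} + E$. It follows that $f^*K_X - g^*K_Y = E$ and that $E$ is
$g$-exceptional. So $(Y,0) \preceq (X,0)$, and Theorem~\ref{pairs} applies.

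(2) This follows from (1) and Theorem~\ref{DK}.
\end{proof}

A pair $(X,\Delta)$ is {\it of quotient type} if there is a quasi-finite
surjective morphism $\pi: U \to X$ from a smooth scheme such that
$\pi^*(K_X+\Delta) = K_U$. Such a pair is klt and defines a smooth
Deligne-Mumford stack $\mathcal{X}$ (\cite[\S 4]{K17}).

\begin{Cor}\label{orbifold}
Let $(X,\Delta)$ be a pair of quotient type such that $K_X+\Delta$ or
$-(K_X+\Delta)$ is big. Then, up to isomorphism, there are only finitely many
pairs $(Y,\Delta')$ of quotient type whose stacks satisfy
$D(\mathcal{Y}) \cong D(\mathcal{X})$.
\end{Cor}

\begin{proof}
The orbifold version of Theorem~\ref{DK} (\cite[\S 4]{K17}) says that every
such pair is $K$-equivalent to $(X,\Delta)$. We apply Theorem~\ref{pairs}.
\end{proof}

\begin{Rem}
(1) Every model which occurs in a minimal model program for $(X,\Delta)$ is
$\preceq (X,\Delta)$, and no model occurs twice (\cite[Lemma 3.38]{KM}). So
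Theorem~\ref{pairs} implies that every such program terminates when
$\pm(K_X+\Delta)$ is big. Termination for pairs of general type is the problem
which motivated \cite{HQZ}; we record this consequence without a claim of
priority.

(2) Caucci and Lombardi \cite{CL} extended Theorem~\ref{DK} to a situation
where $\pm K_X$ is only big over an abelian variety $T$. Then
$L = \pm K_X + h^*H$ is big for the given morphism $h: X \to T$ and some
divisor $H$. Since $h$ induces a morphism on every smooth model, we have
$f^*L = g^*L_Y$ for every smooth $K$-equivalent model $Y$. By
Lemma~\ref{alpha}, these models lie in a single set $\M(X,A)$ as above. So
they are finite in number in this case as well.

(3) Our proof does not give an explicit bound for the number of partners.
\end{Rem}


\section{Fourier-Mukai partners of elliptic $3$-folds}

As in \cite{Le}, we take a $3$-fold with an infinite sequence of flops and
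distinguish the resulting models by the position of a blown-up point. The
flops come from two covering involutions, as on the hypersurfaces of Wehler
type studied in \cite{CO}.

\begin{Expl}\label{example}
We choose a surface $S$, a divisor $L$ and a point $s \in S$ from the
following list. The last column is justified in Lemma~\ref{kappa}.
\[
\begin{array}{c|c|c|c}
S & L & s & \text{Iitaka dimension} \\ \hline
\PP^1 \times \PP^1 & (2,2),\ (2,3),\ (3,3) & \text{any}
& \kappa(K) = 0,\ 1,\ 2 \\
\PP^1 \times \PP^1 & (1,1) & \text{any} & \kappa(-K) = 0 \\
\PP^2 & \text{a line} & \text{any} & \kappa(-K) = 1 \\
\mathbb{F}_1 & \text{pull-back of a line} & s \in \sigma & \kappa(-K) = 2
\end{array}
\]
Here $\sigma$ is the exceptional curve of $\mathbb{F}_1 \to \PP^2$.

Let $X \subset \PP^1 \times \PP^1 \times S$ be a very general member of the
free linear system $|2H_1+2H_2+L|$, where $H_i$ is the pull-back of a point of
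the $i$-th factor. It is a smooth $3$-fold, the projection $\pi: X \to S$ is a
fibration by curves of genus $1$, and $K_X \sim \pi^*(K_S+L)$. We have
\[
\Pic(X) = \mathbb{Z}H_1 \oplus \mathbb{Z}H_2 \oplus \pi^*\Pic(S).
\]
This is the Lefschetz theorem when $L$ is ample. In the last row it holds
because $X$ is the blowing-up of a $3$-fold of the preceding row along a
smooth fiber. In particular $H^1(X,\mathcal{O}_X) = 0$.

The fiber $C = \pi^{-1}(s)$ is a very general curve of bidegree $(2,2)$. Any
two non-isomorphic line bundles of degree $2$ on an elliptic curve embed it as
such a curve. So $C$ is smooth and $(H_1-H_2)|_C$ is not a torsion class.

Let $\iota_i$ be the birational involution of $X$ defined by the morphism of
degree $2$ to the product of the $i$-th factor and $S$. It is biregular over
the open subset $S^0 \subset S$ where the fibers are smooth. For $x \in C$ we
have $x + \iota_i(x) \sim H_i|_C$. Hence $\tau = \iota_1 \circ \iota_2$ acts on
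$C$ as a translation of infinite order. We fix $x_0 \in C$ and put
$x_j = \tau^j(x_0)$ for $j \in \mathbb{Z}$. Let $Y_j \to X$ be the blowing-up
at $x_j$, with exceptional divisor $E_j$.
\end{Expl}

\begin{Lem}\label{kappa}
The $Y_j$ are Fourier-Mukai partners of one another, and they have the Iitaka
dimensions given in the list.
\end{Lem}

\begin{proof}
The map $\tau^j$ induces a birational map $Y_0 \dashrightarrow Y_j$ over $S$
which is an isomorphism over $S^0$ and sends $E_0$ to $E_j$. The canonical
divisor of $Y_j$ is linearly equivalent to the sum of $2E_j$ and the pull-back
of $K_S+L$. So $Y_0$ and $Y_j$ are $K$-equivalent. Smooth projective $3$-folds
which are $K$-equivalent have equivalent derived categories (\cite{Br},
\cite[Theorem 1.7]{K02}).

In the first row, $\kappa(Y_j,K_{Y_j}) = \kappa(S,K_S+L) = 0,1,2$. In the
other rows we put $M = -(K_S+L)$, which is ample. Since $\pi$ has connected
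fibers and is smooth at $x_j$, we have
\[
H^0(Y_j,-dK_{Y_j}) = \{u \in H^0(S,dM) \mid \ord_s u \ge 2d\}.
\]
This space has dimension $1$ in the second row, where $M = (1,1)$, and
dimension $2d+1$ in the third row, where $M$ is a conic. In the last row
$M \sim \sigma + 2l$ for the fiber $l$ of the ruling through $s$, and this
divisor has multiplicity $3$ at $s$. Multiplication by the equation of
$2d(\sigma+2l)$ therefore embeds $H^0(S,dM)$ into $H^0(Y_j,-3dK_{Y_j})$. So the
Iitaka dimension is $2$.
\end{proof}

\begin{Lem}\label{orbit}
Every orbit of $\Aut(X)$ meets $C$ in a finite set.
\end{Lem}

\begin{proof}
We claim that there is a subgroup $\Gamma \subset \Aut(X)$ of finite index
whose elements descend to automorphisms of $S$ and fix $H_1+H_2$ modulo
$\pi^*\Pic(S)$. This suffices. Indeed, if an element of $\Gamma$ sends a point
of $C$ into $C$, then it restricts to an automorphism of $C$ preserving the
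ample line bundle $\mathcal{O}_C(H_1+H_2)$, and such automorphisms form a
finite group.

Assume first that $S = \PP^1 \times \PP^1$. A divisor
$a_1H_1+a_2H_2+\pi^*P$ has numerically trivial square if and only if
\[
a_1a_2L + 2(a_1+a_2)P \equiv 0, \qquad
a_1(L \cdot P) + (P^2) = a_2(L \cdot P) + (P^2) = 0.
\]
If $a_1a_2 \ne 0$, then $P \equiv -cL$ with $c \ne 0$. The last two equations
give $a_1 = a_2 = c$, which contradicts the first. So $a_1a_2 = 0$, and the
divisor is a multiple of the class of a fiber of one of the four projections
$X \to \PP^1$. Hence $\Aut(X)$ permutes these four classes, and we take for
$\Gamma$ the subgroup which fixes each of them.

In the other cases $-K_X$ is the pull-back of an ample divisor on $S$, so all
the automorphisms descend to $S$. The equation of $X$ is a quadratic form on
the first factor $\PP^1$. Its three coefficients have a common zero on
$\PP^1 \times S$, because $((2H_2+L)^3) = 6(L^2) > 0$. So a fiber of $\pi$
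contains a curve of bidegree $(1,0)$, and similarly for $(0,1)$. It follows
that the $\pi$-nef cone in $\Pic(X)/\pi^*\Pic(S)$ is spanned by $H_1$ and
$H_2$. Thus we can take $\Gamma = \Aut(X)$.
\end{proof}

\begin{Thm}\label{sharp'}
Let $n \ge 3$ and $k \in \{-\infty, 0, 1, \dots, n-1\}$, and choose a sign.
Then there is a smooth projective $n$-fold $Y$ with $\kappa(Y, \pm K_Y) = k$
which has infinitely many pairwise non-isomorphic Fourier-Mukai partners.
\end{Thm}

\begin{proof}
We first show that the $Y_j$ of Example~\ref{example} fall into infinitely
many isomorphism classes. Consider the divisors $E \cong \PP^2$ with normal
bundle $\mathcal{O}(-1)$ on a smooth projective $3$-fold. Two distinct such
divisors $E$ and $E'$ are disjoint. Otherwise $E|_{E'}$ would be ample, while
$E$ is negative on the curves in $E \cap E'$. Hence their numerical classes
are linearly independent, and there are finitely many of them.

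Suppose that infinitely many $Y_j$ are isomorphic to one $3$-fold. Then
infinitely many of the isomorphisms send $E_j$ to the same divisor. By
contracting it, we see that infinitely many of the points $x_j \in C$ lie in
one orbit of $\Aut(X)$. This contradicts Lemma~\ref{orbit}.

By Lemma~\ref{kappa}, the theorem is proved for $n = 3$ and $k \ge 0$. For
$k = -\infty$ we use the examples of positive Iitaka dimension for the
opposite sign.

If $n > 3$, let $T$ be a product of $n-3$ smooth projective curves. The
varieties $Y_j \times T$ are Fourier-Mukai partners of one another. Since the
Albanese variety of $Y_j$ is trivial, Fujita's cancellation theorem \cite{F}
says that $Y_i \times T \cong Y_j \times T$ implies $Y_i \cong Y_j$. The Iitaka
dimension of $\pm K$ is additive on products. By choosing the genera of the
curves among $0$, $1$ and $2$, we can give $\kappa(T,\pm K_T)$ any value from
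$0$ to $n-3$. So we obtain all the required values of $k$.
\end{proof}

\begin{Rem}
None of these examples is minimal. We do not settle Conjecture~\ref{FM} for
minimal varieties which are not of general type. That case is tied to the
conjecture on the finiteness of minimal models up to isomorphism; see
\cite{Se} for a recent account.
\end{Rem}


\end{document}
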